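\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\NN}{\widetilde{\mathcal N}}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Almost isometries of noncommutative $L_p$-spaces]{Almost isometries of Schatten ideals and of noncommutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1<p<\infty$, $p\neq2$. It is shown that an almost isometric linear embedding of one Schatten ideal $\C_p$ into another is close in the operator norm to an isometry $x\mapsto u(x\otimes a\oplus x^t\otimes b)w^*$, with an error independent of the dimensions. More generally, let $\M$ be an injective factor or a semifinite injective algebra with separable predual, and let $\N$ be any von Neumann algebra. Every almost isometric embedding $L_p(\M)\to L_p(\N)$ has almost $1$-complemented range and is close to an isometry into $L_p(\N\bar\otimes\B(l_2))$. The amplification cannot be omitted in general, but a surjective almost isometry is close to a surjective isometry. These are noncommutative counterparts of the theorems of Dor, Schechtman and Alspach.
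\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a complex separable Hilbert space, of finite or infinite dimension, and let $\C_p(H)$ be the ideal of compact operators on $H$ with $p$-summable singular values. This is the $L_p$-space of the von Neumann algebra $\B(H)$. Throughout, $1<p<\infty$ and $p\neq2$, and isometries are linear but need not be surjective. A linear map $T$ is called an {\it $\e$-isometry} if
$$(1-\e)\|x\|\leq\|Tx\|\leq\|x\|\quad\text{for all }x.$$

By \cite{Ar}, a surjective isometry of $\C_p(H)$ is given by $x\mapsto uxw$ or $x\mapsto ux^tw$, where $u,w$ are unitary and $x^t$ is the transpose. This description was extended to minimal ideals in \cite{So}, to perfect ideals in \cite{AC}, and to symmetric spaces over semifinite algebras in \cite{HS,FGHS}. By Yeadon's theorem \cite{Ye}, an arbitrary isometry between Schatten ideals has the form
\begin{equation}\label{form}
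V(x)=u\,(x\otimes a\oplus x^t\otimes b)\,w^*,
\end{equation}
where $u,w$ are isometries of Hilbert spaces and $\|a\|_p^p+\|b\|_p^p=1$. The proofs rest on exact identities (Hermitian operators, or equality in Clarkson's inequality). They do not show whether the structure survives a small distortion of the norm.

For commutative $L_p$-spaces it does. Dor \cite{Do} ($p=1$) and Schechtman \cite{Sc} ($p>1$) proved that the range of an $\e$-isometry between $L_p$-spaces is well complemented, and Alspach \cite{Al} proved that the map is close to an isometry. The noncommutative results known to us concern the endpoints, where the space or its dual is an algebra. Ozawa \cite{Oz} treated almost {\it completely} isometric embeddings between preduals. Almost isometric isomorphisms of von Neumann algebras were studied in \cite{RR} in the completely bounded setting, and in \cite{Ro} under cohomological assumptions which are established in general in the preprint \cite{OA}. A related stability theorem, for approximate homomorphisms of the hyperfinite II$_1$ factor in the trace norm, is proved in \cite{AT}. For $1<p<\infty$ we know of no earlier dimension-free result, even for maps between matrix spaces.

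Here we obtain the noncommutative versions of these commutative theorems. Let $\M$ be an injective factor or a semifinite injective algebra with separable predual, let $\N$ be an arbitrary von Neumann algebra, and let $T\colon L_p(\M)\to L_p(\N)$ be an $\e$-isometry. No positivity and no assumption on matrix amplifications is imposed. For a function $\omega(\e)\to0$ depending only on $p$, we prove the following (Theorems \ref{main} and \ref{schatten}).
\begin{itemize}
\item $T$ is within $\omega(\e)$ of an isometry into $L_p(\N\bar\otimes\B(l_2))$.
\item The range of $T$ is $(1+\omega(\e))$-complemented in $L_p(\N)$.
\item If $T$ is surjective, it is within $\omega(\e)$ of a surjective isometry. In particular, $\M$ and $\N$ are Jordan $*$-isomorphic when $\e$ is small.
\item If $T$ maps $\C_p(H)$ into $\C_p(K)$, it is within $\omega(\e)$ of an isometry (\ref{form}) into $\C_p(K)$.
\end{itemize}
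In contrast with Alspach's theorem, the amplification in the first assertion is needed even when $\M$ and $\N$ are hyperfinite II$_1$ factors (Proposition \ref{example}).

The main step is the case of a finite-dimensional $\M$, with bounds independent of $\M$ (Theorem \ref{finite}). Compactness controls $T$ only on corners of bounded size. We join these corners by a minimax argument. The quantities to be minimized are quadratic forms on the Hilbert space, so they can be tested on an orthonormal basis, where an inequality of Dor's type applies.

\section{Preliminaries}

For a von Neumann algebra $\N$ we denote by $L_q(\N)$ its Haagerup spaces and by $\tr$ the trace functional on $L_1(\N)$; see \cite{PX}. For semifinite $\N$ these may be identified with the usual tracial spaces. We write $\|y\|$ for the norm in $L_p$, denote by $p'$ the conjugate exponent, and put $\langle y,z\rangle=\tr(z^*y)$ for $y\in L_p(\N)$, $z\in L_{p'}(\N)$. The left and right supports of $y$ are $l(y)$ and $r(y)$. Elements $y,z$ are {\it orthogonal} if $l(y)l(z)=r(y)r(z)=0$; then $\|y+z\|^p=\|y\|^p+\|z\|^p$. We put
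$$\NN=\N\bar\otimes\B(l_2),\qquad P=1\otimes e_{11},$$
and identify $\N$ with $P\NN P$ and $L_p(\N)$ with $PL_p(\NN)P$.

The letter $\omega$ stands for a nondecreasing function which depends only on $p$ and satisfies $\omega(t)\to0$ as $t\to0$. It may change from one occurrence to the next. The number $\e>0$ is always assumed to be smaller than a constant depending only on $p$.

If $y=s|y|$ is the polar decomposition of $y\in L_q(\N)$, the Mazur map is $M_{q,r}(y)=s|y|^{q/r}\in L_r(\N)$. For $1\leq q,r<\infty$ it is H\"older continuous on balls, with constants independent of $\N$ \cite{Ri}. For $x,y\in L_p(\N)$ put
$$y^\#=M_{p,p'}(y),\qquad x\diamond y=M_{1,p}(x|y|^{p-1})\in L_p(\N).$$
Then $\langle y,y^\#\rangle=\|y\|^p=\|y^\#\|_{p'}^{p'}$. Since $|y|^{p-1}=M_{1,p'}(y^*y^\#)$, the operation $\diamond$ is uniformly continuous on bounded sets, uniformly in $\N$. Also $(tx)\diamond(ty)=t(x\diamond y)$ for $t>0$.

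The spaces $L_p(\N)$ are uniformly convex, uniformly in $\N$ \cite{PX}. Hence, if $\|y\|\leq1=\|z\|$ and $\Pi$ is a contractive projection on $L_p(\N)$, then
\begin{align}
\re\langle y,z^\#\rangle\geq1-\gamma\quad&\Longrightarrow\quad\|y-z\|\leq\omega(\gamma),\label{u1}\\
\|\Pi y\|\geq1-\gamma\quad&\Longrightarrow\quad\|y-\Pi y\|\leq\omega(\gamma).\label{u2}
\end{align}
Applying (\ref{u2}) to the column with entries $c^*y$ and $(1-cc^*)^{1/2}y$, we get for a contraction $c\in\N$
\begin{equation}\label{u3}
\|c^*y\|=\|y\|\quad\Longrightarrow\quad cc^*y=y.
\end{equation}

We use the following two results. The first is stated in \cite{Ra} for ultrapowers; the version below follows by passing to $\bigoplus_n\N_n$.

\begin{theorem}[\cite{Ra}]\label{raynaud}
Let $\N_n$ be von Neumann algebras and let $\mathcal U$ be a free ultrafilter on $\mathbb N$. There is a von Neumann algebra $\N$, containing the $C^*$-ultraproduct $\N_0=\prod_{\mathcal U}\N_n$ as a weak$^*$ dense subalgebra, such that $L_q(\N)=\prod_{\mathcal U}L_q(\N_n)$ for $1\leq q<\infty$. The action of $\N_0$, products, adjoints, $\tr$ and the Mazur maps are computed coordinatewise.
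\end{theorem}

\begin{theorem}[{\cite{Ye}, \cite[Theorem 3.1]{JRS}}]\label{yeadon}
Let $\M$ be semifinite and let $V\colon L_p(\M)\to L_p(\N)$ be an isometry. Then $V(x)=UBJ(x)$ for $x\in\M\cap L_p(\M)$, where $J\colon\M\to\N$ is a normal Jordan $*$-monomorphism, $B$ is a positive operator commuting with $J(\M)$, and $U\in\N$ is a partial isometry with $U^*U=J(1)=r(B)$.
\end{theorem}

Recall that $J=J'+J''$, where $J'$ is a $*$-homomorphism and $J''$ is a $*$-antihomomorphism, with orthogonal ranges lying in the von Neumann algebra generated by $J(\M)$. For $\alpha,\beta\in H$ let $\alpha\beta^*$ be the operator $\zeta\mapsto(\zeta,\beta)\alpha$, and let $e_1,e_2,\dots$ be a fixed orthonormal basis of $H$.

\begin{proposition}\label{exact}
Let $2\leq\dim H<\infty$ and let $V\colon\C_p(H)\to L_p(\N)$ be an isometry. There are orthogonal $a,b\in L_p(\N)$, linear maps $u,t\colon H\to\N$ and conjugate linear maps $u',t'\colon H\to\N$ such that
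\begin{equation}\label{rankone}
V(\alpha\beta^*)=u(\alpha)\,a\,t(\beta)^*+u'(\beta)\,b\,t'(\alpha)^*
\end{equation}
and $u(\alpha)^*u'(\beta)=t(\alpha)^*t'(\beta)=0$ for all $\alpha,\beta$. For a unit vector $\alpha$, the elements $u(\alpha),u'(\alpha),t(\alpha),t'(\alpha)$ are partial isometries with initial projections $l(a),l(b),r(a),r(b)$, and they equal these projections when $\alpha=e_1$. Moreover,
$$a=V(e_1e_1^*)\diamond V(e_2e_1^*),\qquad b=V(e_1e_1^*)\diamond V(e_1e_2^*).$$
\end{proposition}

\begin{proof}
In the notation of Theorem \ref{yeadon}, put $a=UBJ'(e_1e_1^*)$, $b=UBJ''(e_1e_1^*)$ and
$$t(\alpha)=J'(\alpha e_1^*),\quad t'(\alpha)=J''(e_1\alpha^*),\quad u(\alpha)=Ut(\alpha)U^*,\quad u'(\alpha)=Ut'(\alpha)U^*.$$
All assertions but the last follow by multiplying out. For the last, note that $V(e_1e_1^*)=a+b$ and
$$|V(e_2e_1^*)|=|a|+t'(e_2)|b|t'(e_2)^*,\qquad|V(e_1e_2^*)|=t(e_2)|a|t(e_2)^*+|b|.$$
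The ranges of $t(e_2)$ and $t'(e_2)$ are orthogonal to $r(a)+r(b)$. Therefore $(a+b)|V(e_2e_1^*)|^{p-1}=a|a|^{p-1}$ and $(a+b)|V(e_1e_2^*)|^{p-1}=b|b|^{p-1}$.
\end{proof}

We say that $\M$ has {\it property} (AF) if it has a faithful normal state $\varphi$ and an increasing sequence of finite-dimensional unital $*$-subalgebras $\M_j$, invariant under the modular group of $\varphi$, whose union is weak$^*$ dense. In this case the spaces $L_p(\M_j)=\M_j\varphi^{1/p}$ form an increasing sequence of subspaces of $L_p(\M)$ with dense union. The inclusions respect the actions of $\M_j$, the map $\xi\mapsto|\xi|^p$ and $\tr$.

Property (AF) is evident for abelian algebras with separable predual, for $\B(H)$, and for infinite tensor products of matrix algebras. It passes to tensor products and to countable direct sums. By \cite{Co,Ha}, it therefore holds for all semifinite injective algebras with separable predual, and for the injective factors of type III$_\lambda$, $0<\lambda\leq1$, with separable predual. It also holds for those of type III$_0$: they are Krieger factors \cite{Co}, so they arise from Markov measures on Bratteli diagrams \cite{DH}, and such measures give states as above \cite[Section 3]{Re}.

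\section{Almost isometric copies of $l_p$ in noncommutative $L_p$-spaces}

This section contains two dimension-free facts about maps defined on $l_p^n$, whose unit vector basis we denote by $(\delta_i)$. The first replaces Dor's disjoint sets by a row contraction. As in \cite{Do}, the proof uses a square function.

\begin{proposition}\label{dor}
Let $T\colon l_p^n\to L_p(\N)$ be an $\e$-isometry, and let $\mu_i\geq0$, $\sum_i\mu_i=1$. There are $c_i\in\N$ with $\sum_ic_ic_i^*\leq1$ and
$$\sum_i\mu_i\|c_i^*T\delta_i\|^p\geq1-\omega(\e).$$
\end{proposition}

\begin{proof}
Put $f_i=\mu_i^{1/p}T\delta_i$ and $S=(\sum_if_if_i^*)^{1/2}$. The polar decomposition of the row $(f_i)$ gives $f_i=Sc_i$, where $\sum_ic_ic_i^*$ is the support of $S$. For $0<\theta\leq p$ set
$$\psi(\theta)=\frac\theta p\log\sum_i\|S^\theta c_i\|_{p/\theta}^{p/\theta}.$$
Thus $\psi(\theta)=\log\|S^\theta c\|_{p/\theta}$, where $c=(c_i)$ and the norm is taken over the algebra $l_\infty^n(\N)$. If $2\theta=\theta_0+\theta_1$, H\"older's inequality gives
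$$\|S^\theta c\|_{p/\theta}^2=\|c^*S^{\theta_0}S^{\theta_1}c\|_{p/2\theta}\leq\|S^{\theta_0}c\|_{p/\theta_0}\|S^{\theta_1}c\|_{p/\theta_1}.$$
So $\psi$ is midpoint convex. Being bounded above, it is convex. Three of its values are
$$\psi(\tfrac12)=\frac1{2p}\log\sum_i\|c_i^*f_i\|^p,\qquad\psi(1)=\frac1p\log\sum_i\|f_i\|^p,\qquad\psi(\tfrac p2)=\frac p2\log\|S\|.$$
In particular, $\log(1-\e)\leq\psi(1)\leq0$.

Let $g=\sum_i\pm f_i$ with independent random signs. Then $1-\e\leq\|g\|\leq1$ and $S^2=\mathbb E\,gg^*$. If $p>2$, the triangle inequality in $L_{p/2}$ gives $\|S\|\leq1$. Since $\frac12<1<\frac p2$, convexity yields
$$\log(1-\e)\leq\psi(1)\leq\tfrac{p-2}{p-1}\,\psi(\tfrac12).$$
If $p<2$, the operator concavity of $t^{p/2}$ gives $\|S\|^p\geq\mathbb E\|g\|^p\geq(1-\e)^p$. Since $\frac12<\frac p2<1$, convexity yields
$$\tfrac p2\log(1-\e)\leq\psi(\tfrac p2)\leq(2-p)\,\psi(\tfrac12).$$
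In both cases $\sum_i\|c_i^*f_i\|^p\geq1-\omega(\e)$.
\end{proof}

The second fact passes from basis vectors to arbitrary vectors. Its commutative form goes back to \cite{Sc}; we include a short proof.

\begin{proposition}\label{diagonal}
Let $T,W\colon l_p^n\to L_p(\N)$ be linear maps such that $\|T\|\leq1$ and the $W\delta_i$ are mutually orthogonal unit vectors. If $\|T\delta_i-W\delta_i\|\leq\gamma$ for all $i$, then $\|T-W\|\leq\omega(\gamma)$.
\end{proposition}

\begin{proof}
The map $\delta_i\mapsto(W\delta_i)^\#$ is isometric on $l_{p'}^n$. Hence the matrix $A_{ij}=\langle T\delta_j,(W\delta_i)^\#\rangle$ is a contraction on $l_p^n$, and $\re A_{ii}\geq1-\gamma$. Fix a unit vector $\xi\in l_p^n$. Let $\theta_i$ be independent random variables equal to $2$ with probability $1/3$ and to $-1$ with probability $2/3$. Regard $f=(\theta_i\xi_i)$ as an element of $L_p(\Omega;l_p^n)$. Since $\mathbb E\theta_i=0$,
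$$\re\mathbb E\langle f,A^*f^\#\rangle=\mathbb E|\theta_1|^p\sum_i\re A_{ii}|\xi_i|^p\geq(1-\gamma)\|f\|^p.$$
By (\ref{u1}) for the exponent $p'$, we get $\|A^*f^\#-f^\#\|_{p'}\leq\omega(\gamma)$. Now
$$\mathbb Ef^\#=\tfrac13(2^{p-1}-2)\,\xi^\#,$$
and the coefficient is nonzero because $p\neq2$. Taking expectations, we obtain $\|A^*\xi^\#-\xi^\#\|_{p'}\leq\omega(\gamma)$. Therefore
$$\re\langle T\xi,(W\xi)^\#\rangle=\re\langle A\xi,\xi^\#\rangle\geq1-\omega(\gamma),$$
and (\ref{u1}) completes the proof.
\end{proof}

\section{Almost isometries of finite-dimensional $L_p$-spaces}

We now prove stability for finite-dimensional domains, with an error independent of the domain. We begin with a single matrix block.

Let $\dim H<\infty$ and let $T\colon\C_p(H)\to L_p(\N)$ be an $\e$-isometry. Guided by Proposition \ref{exact}, define
\begin{equation}\label{anchor}
a=T(e_1e_1^*)\diamond T(e_2e_1^*),\qquad b=T(e_1e_1^*)\diamond T(e_1e_2^*).
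\end{equation}
If $\dim H=1$, put $a=T(e_1e_1^*)$ and $b=0$ instead. Note that $\|a\|,\|b\|\leq1$. For $y\in\N$ and a unit vector $\alpha\in H$ set
\begin{align*}
\Delta_1(y,\alpha)&=\|a\|^p-\re\langle T(\alpha e_1^*),ya^\#\rangle,\\
\Delta_2(y,\alpha)&=\|b\|^p-\re\langle T(e_1\alpha^*),yb^\#\rangle,\\
\Delta_3(y,\alpha)&=\|a\|^p-\re\langle T(e_1\alpha^*),a^\#y^*\rangle,\\
\Delta_4(y,\alpha)&=\|b\|^p-\re\langle T(\alpha e_1^*),b^\#y^*\rangle.
\end{align*}

\begin{proposition}\label{local}
Let $\gamma\geq\e$, let $\alpha,\beta\in H$ be unit vectors, and let $c\in\N$ be a contraction.

$(i)$ $\big|\,\|a\|^p+\|b\|^p-1\big|\leq\omega(\gamma)$.

$(ii)$ If $\|c^*T(\alpha\beta^*)\|\geq1-\gamma$, there are $y,y'\in\N$ with $yy^*+y'y'^*\leq1$ such that $\Delta_1(cy,\alpha)$ and $\Delta_2(cy',\beta)$ are at most $\omega(\gamma)$.

$(iii)$ If $\|T(\alpha\beta^*)c\|\geq1-\gamma$, there are $z,z'\in\N$ with $zz^*+z'z'^*\leq1$ such that $\Delta_3(cz,\beta)$ and $\Delta_4(cz',\alpha)$ are at most $\omega(\gamma)$.

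$(iv)$ If $y,y',z,z'\in\N$ are contractions and $\Delta_1(y,\alpha)$, $\Delta_2(y',\beta)$, $\Delta_3(z,\beta)$, $\Delta_4(z',\alpha)$ are at most $\gamma$, then
$$\|T(\alpha\beta^*)-yaz^*-y'bz'^*\|\leq\omega(\gamma).$$
\end{proposition}

\begin{proof}
Suppose that one of the assertions fails. Then there is a sequence of data with $\gamma_n\to0$ for which the corresponding error stays above some $\eta>0$. Replace $H_n$ by the span of $e_1,e_2,\alpha_n,\beta_n$, omitting $e_2$ if $\dim H_n=1$. After passing to a subsequence we may assume that $H_n=H$ is fixed, $\alpha_n\to\alpha$ and $\beta_n\to\beta$.

Let $\N$ and $\N_0$ be as in Theorem \ref{raynaud}. The map $V(x)=(T_nx)_n$ is an isometry $\C_p(H)\to L_p(\N)$, so it has the form (\ref{rankone}). For $\dim H=1$ this is trivially so, with $b=0$ and $u'=t'=0$. By (\ref{anchor}), the elements $a,b$ of Proposition \ref{exact} are $(a_n)_n$ and $(b_n)_n$. Hence the functions $\Delta_i$ of the $T_n$ converge along $\mathcal U$ to those of $V$. As $\|a\|^p+\|b\|^p=\|V(e_1e_1^*)\|^p=1$, assertion $(i)$ cannot fail.

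We have $V(\alpha e_1^*)=u(\alpha)a+bt'(\alpha)^*$ and $t'(\alpha)^*r(a)=0$. Thus
$$\Delta_1(y,\alpha)=\|a\|^p-\re\tr\big(y^*u(\alpha)|a^*|^p\big).$$
In particular $\Delta_1(u(\alpha),\alpha)=0$. Conversely, let $\|y\|_\infty\leq1$ and $\Delta_1(y,\alpha)\leq0$. The equality case of the Cauchy--Schwarz inequality in $L_2(\N)$ gives $y|a^*|^{p/2}=u(\alpha)|a^*|^{p/2}$, that is, $ya=u(\alpha)a$. In the same way, $\Delta_2(\cdot,\beta)$, $\Delta_3(\cdot,\beta)$ and $\Delta_4(\cdot,\alpha)$ vanish at $u'(\beta)$, $t(\beta)$ and $t'(\alpha)$ respectively. If they are nonpositive at contractions $y'$, $z$ and $z'$, then
$$y'b=u'(\beta)b,\qquad az^*=at(\beta)^*,\qquad bz'^*=bt'(\alpha)^*.$$
Together with (\ref{rankone}), this shows that $(iv)$ cannot fail.

Suppose that $(ii)$ fails, and put $c=(c_n)_n\in\N_0$. The weak$^*$ continuous function
$$(y,y')\mapsto\max\{\Delta_1(cy,\alpha),\Delta_2(cy',\beta)\}$$
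is at least $\eta$ on all row contractions over $\N_0$. By Kaplansky's density theorem, the same holds over $\N$. On the other hand, (\ref{u3}) gives $cc^*V(\alpha\beta^*)=V(\alpha\beta^*)$. The left support of $V(\alpha\beta^*)$ is $u(\alpha)u(\alpha)^*+u'(\beta)u'(\beta)^*$, so $cc^*u(\alpha)=u(\alpha)$ and $cc^*u'(\beta)=u'(\beta)$. Hence the function vanishes at the row contraction $(c^*u(\alpha),c^*u'(\beta))$, a contradiction. For $(iii)$ use the right support and the row $(c^*t(\beta),c^*t'(\alpha))$.
\end{proof}

Now let $F=\bigoplus_k\B(H_k)$ be finite-dimensional, so that $L_p(F)$ is the $l_p$-sum of the spaces $\C_p(H_k)$. Put $m=2\sum_k\dim H_k$. Let $T\colon L_p(F)\to L_p(\N)$ be an $\e$-isometry, and let $a_k,b_k,\Delta_i^k$ be the objects associated with its restriction to $\C_p(H_k)$.

We identify a row $v\in M_{1,m}(\N)$ with a family of linear maps $v_k\colon H_k\to\N$ and conjugate linear maps $v_k'\colon H_k\to\N$; the entries of the row are the $v_k(e_i)$ and $v_k'(e_i)$. The row is a contraction if and only if
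\begin{equation}\label{row}
\sum_{k,i}\big(v_k(\alpha_{ki})v_k(\alpha_{ki})^*+v_k'(\beta_{ki})v_k'(\beta_{ki})^*\big)\leq1,
\end{equation}
where $(\alpha_{ki})_i$ and $(\beta_{ki})_i$ are orthonormal bases of $H_k$. The sum does not depend on the choice of these bases.

\begin{proposition}\label{minimax}
There are contractions $v,w\in M_{1,m}(\N)$ such that
$$\Delta_1^k(v_k(\alpha),\alpha),\quad\Delta_2^k(v_k'(\alpha),\alpha),\quad\Delta_3^k(w_k(\alpha),\alpha),\quad\Delta_4^k(w_k'(\alpha),\alpha)$$
are at most $\omega(\e)$ for all $k$ and all unit vectors $\alpha\in H_k$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the disjoint union of two copies of the unit sphere of each $H_k$. For a row contraction $v$, define $D_v\in C(\Sigma)$ to be $\Delta_1^k(v_k(\alpha),\alpha)$ on the first copy and $\Delta_2^k(v_k'(\alpha),\alpha)$ on the second. The row contractions form a weak$^*$ compact convex set, and $D_v$ depends on $v$ affinely and continuously. By the minimax theorem, it is enough to find, for each probability measure $\mu$ on $\Sigma$, a row contraction $v$ with $\int D_v\,d\mu\leq\omega(\e)$.

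On each sphere, $D_v$ is the restriction of a Hermitian quadratic form in $\alpha$. Its integral therefore depends only on the positive operator $\int\alpha\alpha^*\,d\mu$. Write these operators, for the two copies of the sphere of $H_k$, as $\sum_i\rho_{ki}\alpha_{ki}\alpha_{ki}^*$ and $\sum_i\sigma_{ki}\beta_{ki}\beta_{ki}^*$, with orthonormal bases $(\alpha_{ki})_i$ and $(\beta_{ki})_i$. Then, for every $v$,
\begin{equation}\label{integral}
\int D_v\,d\mu=\sum_{k,i}\Big(\rho_{ki}\Delta_1^k(v_k(\alpha_{ki}),\alpha_{ki})+\sigma_{ki}\Delta_2^k(v_k'(\beta_{ki}),\beta_{ki})\Big).
\end{equation}

The numbers $\mu_{ki}=\rho_{ki}+\sigma_{ki}$ have sum $1$, and the operators $\alpha_{ki}\beta_{ki}^*$ are isometrically equivalent to the unit vector basis of $l_p^{m/2}$. Proposition \ref{dor} provides $c_{ki}\in\N$ with $\sum c_{ki}c_{ki}^*\leq1$ and
$$\sum_{k,i}\mu_{ki}\|c_{ki}^*T(\alpha_{ki}\beta_{ki}^*)\|^p\geq1-\omega(\e).$$
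By Chebyshev's inequality, $\|c_{ki}^*T(\alpha_{ki}\beta_{ki}^*)\|\geq1-\omega(\e)$ outside an exceptional set of indices of total weight at most $\omega(\e)$. For the nonexceptional indices take $y_{ki},y_{ki}'$ from Proposition \ref{local}$(ii)$, and for the exceptional ones put $y_{ki}=y_{ki}'=0$. Define $v$ by
$$v_k(\alpha_{ki})=c_{ki}y_{ki},\qquad v_k'(\beta_{ki})=c_{ki}y_{ki}'.$$
Then (\ref{row}) holds. In (\ref{integral}), a nonexceptional index contributes at most $\mu_{ki}\omega(\e)$ and an exceptional one at most $\mu_{ki}$. Hence $\int D_v\,d\mu\leq\omega(\e)$.

The row $w$ is obtained in the same way, using Proposition \ref{dor} for the adjoints $T(\alpha_{ki}\beta_{ki}^*)^*$ and Proposition \ref{local}$(iii)$.
\end{proof}

Call an isometry $W\colon L_p(F)\to L_p(\NN)$ {\it standard} if
\begin{equation}\label{standard}
W(x)=\tilde v\,Y(x)\,\tilde w^*,\qquad Y(x)=\bigoplus_k\big(x_k\otimes a_k\oplus x_k^t\otimes b_k\big)\in L_p(M_m(\N)).
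\end{equation}
Here $\|a_k\|^p+\|b_k\|^p=1$, $b_k=0$ whenever $\dim H_k=1$, and $\tilde v,\tilde w\in M_{m+1,m}(\N)$ satisfy $\tilde v^*\tilde v=\tilde w^*\tilde w=1$. We regard $M_{m+1}(\N)$ as the upper left corner of $\NN$.

\begin{theorem}\label{finite}
For every finite-dimensional von Neumann algebra $F$ and every $\e$-isometry $T\colon L_p(F)\to L_p(\N)$ there is a standard isometry $W$ with $\|T-W\|\leq\omega(\e)$.
\end{theorem}

\begin{proof}
Take $v,w$ from Proposition \ref{minimax}. Divide each pair $a_k,b_k$ by $(\|a_k\|^p+\|b_k\|^p)^{1/p}$, which is within $\omega(\e)$ of $1$ by Proposition \ref{local}$(i)$. Define $Y$ by (\ref{standard}) with the normalized pairs. For unit vectors $\alpha,\beta\in H_k$,
$$vY(\alpha\beta^*)w^*=v_k(\alpha)\,a_k\,w_k(\beta)^*+v_k'(\beta)\,b_k\,w_k'(\alpha)^*.$$
By Proposition \ref{local}$(iv)$, this is within $\omega(\e)$ of $T(\alpha\beta^*)$. Put
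$$\tilde v=\begin{pmatrix}v\\(1-v^*v)^{1/2}\end{pmatrix},\qquad\tilde w=\begin{pmatrix}w\\(1-w^*w)^{1/2}\end{pmatrix},$$
and let $W$ be given by (\ref{standard}). Then $PW(x)P=vY(x)w^*$. For $x=\alpha\beta^*$ we thus have $\|PW(x)P\|\geq1-\omega(\e)$, and (\ref{u2}) gives $\|Wx-Tx\|\leq\omega(\e)$.

Every element of $L_p(F)$ lies in the span of mutually orthogonal operators of the form $\alpha\beta^*$, by the Schmidt decomposition. Their images under $W$ are mutually orthogonal. It remains to apply Proposition \ref{diagonal} to each such span.
\end{proof}

\section{Almost isometries of $L_p(\M)$ and of Schatten ideals}

In this section we prove the main results, Theorems \ref{main} and \ref{schatten}. The passage from Theorem \ref{finite} to infinite dimensions uses dilation followed by averaging, a scheme familiar from the stability theory of group representations \cite{Kaz,DOT}.

Let $\M$ have property (AF), and let $T\colon L_p(\M)\to L_p(\N)$ be an $\e$-isometry. For each $j$ choose a standard isometry $W_j$ on $L_p(\M_j)$ which is within $\omega(\e)$ of the restriction of $T$. Write $W_j=W_j'+W_j''$, where $W_j'$ contains the terms $x_k\otimes a_k$ of (\ref{standard}) and $W_j''$ contains the terms $x_k^t\otimes b_k$. Both maps are contractions. We first check that this splitting hardly depends on $j$.

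\begin{proposition}\label{split}
For every $\zeta\in\bigcup_jL_p(\M_j)$ there is $y\in L_p(\N)$ such that $\|W_i''\zeta-y\|\leq\omega(\e)\|\zeta\|$ for all sufficiently large $i$.
\end{proposition}

\begin{proof}
Let $q_j$ be the sum of the units of the one-dimensional blocks of $\M_j$. A character of $\M_{j+1}$ restricts to a character of $\M_j$, so $q_{j+1}\leq q_j$. Choose $j$ such that $\zeta\in L_p(\M_j)$ and $\|(q_j-q_i)\zeta\|\leq\e\|\zeta\|$ for all $i\geq j$. Since $W_i''(q_i\zeta)=0$, we may replace $\zeta$ by $(1-q_j)\zeta$.

As $n\leq3\lfloor n/2\rfloor$ for $n\geq2$, the Schmidt decomposition splits $(1-q_j)\zeta$ into three elements $\xi\in L_p(\M_j)$ with $\|\xi\|\leq\|\zeta\|$, whose rank in each block is at most half the size of the block. For such $\xi$ there is a partial isometry $s\in\M_j$ with $\xi ss^*=\xi$ and $\xi s^*s=0$. In every block of $\M_i$, $i\geq j$, we then have $\xi|\xi s|^{p-1}=0$ and $|(\xi s)^t|=|\xi^t|$. By (\ref{standard}),
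$$W_i(\xi)\diamond W_i(\xi s)=W_i''(\xi).$$
By the uniform continuity and homogeneity of $\diamond$, the left side is within $\omega(\e)\|\xi\|$ of $T(\xi)\diamond T(\xi s)$. The latter belongs to $L_p(\N)$ and does not depend on $i$.
\end{proof}

Put $\A_j=\M_j\oplus\M_j^{op}$, and let $\A$ be the norm closure of $\bigcup_j\A_j$. Let $G_j$ be the unitary group of $\A_j$, and let $G=\bigcup_jG_j$. The group $G$ acts isometrically on $L_p(\M)$ by $g\xi=g_1\xi g_2$, where $g=(g_1,g_2)$. A bounded linear map $W\colon L_p(\M)\to L_p(\NN)$ is called {\it equivariant} if there are a $*$-homomorphism $\lambda$ and a $*$-antihomomorphism $\rho$ of $\A$ into $\NN$, not necessarily unital, such that
\begin{equation}\label{equiv}
W(g\xi)=\lambda(g)W(\xi)\rho(g),\qquad g\in G,\ \xi\in L_p(\M).
\end{equation}

\begin{proposition}\label{normalize}
If $W$ is equivariant and $\|W-T\|\leq\omega(\e)$, then there is an isometry $V$ with the same range as $W$ such that $\|V-T\|\leq\omega(\e)$.
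\end{proposition}

\begin{proof}
In (\ref{equiv}) replace $g_1$ by $\tau g_1$, $|\tau|=1$, and compare the coefficients of $\tau$. Since the unitaries span $\M_j$, we get
$$W(x\xi y)=\lambda(x,0)W(\xi)\rho(0,y)+\lambda(0,y)W(\xi)\rho(x,0),\qquad x,y\in\M_j.$$
So for $\xi\in L_p(\M_j)$ the left and right supports of $W\xi$ lie under the images of the projection $(l(\xi),r(\xi))$ under $\lambda$ and $\rho$ respectively. Hence $W$ preserves orthogonality on $L_p(\M_j)$. Also $\|W(g\xi)\|=\|W\xi\|$, and the rank one unit vectors of a block form one $G_j$-orbit. By the Schmidt decomposition,
$$\|W\xi\|^p=\tr(h_j|\xi|^p),\qquad\xi\in L_p(\M_j),$$
for a positive central element $h_j\in\M_j$ with $\|h_j-1\|_\infty\leq\omega(\e)$.

A weak$^*$ cluster point $h$ of $(h_j)$ is central in $\M$ and satisfies $\|h-1\|_\infty\leq\omega(\e)$. Moreover, $\|W\xi\|=\|h^{1/p}\xi\|$ for $\xi\in\bigcup_jL_p(\M_j)$, and hence for all $\xi$. Put $V\xi=W(h^{-1/p}\xi)$.
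\end{proof}

\begin{theorem}\label{main}
Let $1<p<\infty$, $p\neq2$. Let $\M$ have property {\rm(AF)}, let $\N$ be any von Neumann algebra, and let $T\colon L_p(\M)\to L_p(\N)$ be an $\e$-isometry. Then, with $\omega$ depending only on $p$:

$(i)$ there is an isometry $V\colon L_p(\M)\to L_p(\N\bar\otimes\B(l_2))$ with $\|T-V\|\leq\omega(\e)$;

$(ii)$ there is a projection of $L_p(\N)$ onto the range of $T$ of norm at most $1+\omega(\e)$;

$(iii)$ if $T$ is surjective, there is a surjective isometry $V\colon L_p(\M)\to L_p(\N)$ with $\|T-V\|\leq\omega(\e)$.
\end{theorem}

\begin{proof}
Limits over $i$ and $j$ below are taken along a free ultrafilter, in the weak or weak$^*$ topology. We write $y\approx z$ if $\|y-z\|\leq\omega(\e)$.

$(i)$ With $\tilde v,\tilde w$ taken from the formula (\ref{standard}) for $W_i$, define on $\A_i$
$$\lambda_i(x,y)=\tilde v\Big(\bigoplus_kx_k\oplus y_k^t\Big)\tilde v^*,\qquad\rho_i(x,y)=\tilde w\Big(\bigoplus_ky_k\oplus x_k^t\Big)\tilde w^*.$$
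These are a $*$-homomorphism and a $*$-antihomomorphism. For $g\in G_i$ and $\xi\in L_p(\M_i)$,
\begin{equation}\label{action}
\lambda_i(g)W_i(\xi)=W_i(g\xi)\rho_i(g)^*=W_i'(g_1\xi)+W_i''(\xi g_2),
\end{equation}
and this element has norm $\|\xi\|$.

The limit of the maps $P\lambda_i(\cdot)P$ extends to a completely positive contraction from the separable $C^*$-algebra $\A$ into $\N$. By Kasparov's form of Stinespring's theorem \cite{Kas}, every such map equals $P\lambda(\cdot)P$ for a $*$-homomorphism $\lambda\colon\A\to\NN$. Applying the same theorem to $\A^{op}$, we find a $*$-antihomomorphism $\rho\colon\A\to\NN$ with $P\rho(\cdot)P=\lim_iP\rho_i(\cdot)P$.

Fix $g\in G$ and a unit vector $\xi\in\bigcup_jL_p(\M_j)$. The right side of (\ref{action}) equals $W_i(g_1\xi)-W_i''(g_1\xi)+W_i''(\xi g_2)$. By Proposition \ref{split}, there is one element $y\in L_p(\N)$, with $\|y\|\geq1-\omega(\e)$, such that
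$$\lambda_i(g)T(\xi)\approx y\approx T(g\xi)\rho_i(g)^*\quad\text{for all large }i.$$
Compressing by $P$ and passing to the limit, we get $P\lambda(g)T(\xi)\approx y\approx T(g\xi)\rho(g)^*P$. The elements $\lambda(g)T(\xi)$ and $T(g\xi)\rho(g)^*$ have norm at most $1$. Therefore (\ref{u2}) allows us to remove $P$:
\begin{equation}\label{key}
\lambda(g)T(\xi)\approx y\approx T(g\xi)\rho(g)^*,\qquad y\in L_p(\N).
\end{equation}
In particular $\|\lambda(1)T\xi\|\geq1-\omega(\e)$, so $\lambda(1)T\xi\approx T\xi$ by (\ref{u2}). Multiplying (\ref{key}) on the left by $\lambda(g)^*$, we obtain $\lambda(g)^*T(g\xi)\rho(g)^*\approx T\xi$. By density, this holds for every unit vector $\xi\in L_p(\M)$. Define
$$W\xi=\lim_j\int_{G_j}\lambda(g)^*T(g\xi)\rho(g)^*\,dg,$$
where $dg$ is the normalized Haar measure. Then $\|W-T\|\leq\omega(\e)$, and the invariance of $dg$ gives (\ref{equiv}). Now apply Proposition \ref{normalize}.

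$(ii)$ Replacing $a_k,b_k$ by $a_k^\#,b_k^\#$ in the formula (\ref{standard}) for $W_j$, we get an isometry $S_j\colon L_{p'}(\M_j)\to L_{p'}(\NN)$ with $\langle W_jx,S_jz\rangle=\langle x,z\rangle$. So $S_j^*$ is a contraction and $S_j^*W_j=I$. The pointwise weak limit of the maps $S_j^*$ restricts to a contraction $Q\colon L_p(\N)\to L_p(\M)$ with $\|QT-I\|\leq\omega(\e)$. The required projection is $T(QT)^{-1}Q$.

$(iii)$ If $T$ is surjective, then (\ref{key}) gives $\|(1-P)\lambda(g)z\|\leq\omega(\e)\|z\|$ for all $z\in L_p(\N)$. This means that $\|(1-P)\lambda(g)P\|_\infty\leq\omega(\e)$. Using also $g^{-1}$, we see that $\|\lambda(g)P-P\lambda(g)\|_\infty\leq\omega(\e)$ for all $g\in G$.

The operators $\lambda(g)+1-\lambda(1)$ form a unitary representation of $G$, whose commutant is that of $\lambda(\A)$. Average the conjugates of $P$ under this representation over $G_j$, and pass to the limit. The result is a self-adjoint element of $\NN$ which commutes with $\lambda(\A)$ and is within $\omega(\e)$ of $P$. Its spectral projection $P_1$ for $[\frac12,\infty)$ has the same two properties. Hence there is a unitary $U_1\in\NN$ with $U_1P_1U_1^*=P$ and $\|U_1-1\|_\infty\leq\omega(\e)$. In the same way we obtain $P_2$ and $U_2$ for $\rho$.

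The map $\xi\mapsto U_1P_1W(\xi)P_2U_2^*$ takes values in $L_p(\N)$ and is within $\omega(\e)$ of $T$. It is equivariant with respect to $U_1P_1\lambda(\cdot)U_1^*$ and $U_2P_2\rho(\cdot)U_2^*$. Proposition \ref{normalize} gives an isometry $V$ into $L_p(\N)$ with $\|V-T\|\leq\omega(\e)$. Since $T$ is invertible and $\|T^{-1}\|\leq(1-\e)^{-1}$, the map $V$ is surjective.
\end{proof}

Isometrically isomorphic $L_p$-spaces come from Jordan $*$-isomorphic algebras \cite{Sh}. So part $(iii)$ has the following consequence for the Banach--Mazur distance $d$.

\begin{corollary}\label{gap}
There is $\e_p>0$ with the following property. If $\M$ has property {\rm(AF)}, $\N$ is any von Neumann algebra and $d(L_p(\M),L_p(\N))<1+\e_p$, then $\M$ and $\N$ are Jordan $*$-isomorphic.
\end{corollary}

For example, the $L_p$-spaces of the Powers factors are mutually isomorphic \cite{HRS}, and Corollary \ref{gap} shows that they are uniformly separated in the Banach--Mazur distance.

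For Schatten ideals no amplification is needed.

\begin{theorem}\label{schatten}
Let $1<p<\infty$, $p\neq2$, and let $H,K$ be separable Hilbert spaces of finite or infinite dimension. For every $\e$-isometry $T\colon\C_p(H)\to\C_p(K)$ there is an isometry $V\colon\C_p(H)\to\C_p(K)$ of the form {\rm(\ref{form})} with $\|T-V\|\leq\omega(\e)$.
\end{theorem}

\begin{proof}
Fix $0<\eta<1$ and put $\delta=(\eta/4)^{p+1}$. Let $\e$ be so small that Theorem \ref{main} provides an isometry $W\colon\C_p(H)\to\C_p(K\otimes l_2)$ with $\|T-W\|\leq\delta$. We shall find $V$ with $\|T-V\|\leq11\eta$.

Apply Theorem \ref{yeadon} and diagonalize $B$. This gives
$$W(x)=uY(x)w^*,\qquad Y(x)=\bigoplus_is_ix^{(i)}.$$
Here $Y(x)$ acts on a finite or countable sum $X$ of copies of $H$, each $x^{(i)}$ is $x$ or $x^t$, $s_1\geq s_2\geq\dots>0$, $\sum_is_i^p=1$, and $u,w\colon X\to K\otimes l_2$ are isometries. Put $t_r=(\sum_{i>r}s_i^p)^{1/p}$, and let $r\geq1$ be the least index with $t_r\leq\eta$. Since $s_r^p+t_r^p>\eta^p$, either $s_r>\eta/2$ or $t_r>\eta/2$. Let $X_r$ and $Y_r$ consist of the first $r$ summands of $X$ and $Y$.

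The projection $P$ has range $K$. Put $D=(1-P)u$. Then $\|DY(x)\|\leq\delta\|x\|$. Multiplying on the right by a projection, we get the same bound for any sum of summands of $Y$. We claim that there is a projection $P'\leq P$ such that
\begin{itemize}
\item[(a)] $(P-P')u$ has norm at most $\eta$ on $X_r$;
\item[(b)] $c=P'u|_{X_r}$ can be written as $c=u'|c|$ with an isometry $u'\colon X_r\to K$.
\end{itemize}

{\it Case 1: $s_r>\eta/2$.} Then $r\leq(2/\eta)^p$. Testing on rank one operators, we get $s_i\|D\zeta\|\leq\delta$ for every unit vector $\zeta$ of the $i$-th summand of $X$. Hence $\|D|_{X_r}\|_\infty\leq r\delta/s_r<1$. With $P'=P$, the operator $c$ is injective, and its polar decomposition gives (b).

{\it Case 2: $t_r>\eta/2$ and $n=\dim H<\infty$.} The distance from $W(1)$ to the operators of rank at most $rn$ is $n^{1/p}t_r>\delta\|1\|$. So the rank of $T(1)$ exceeds $rn$, and $\dim K>\dim X_r$. With $P'=P$, the polar part of $c$ extends to an isometry.

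{\it Case 3: $t_r>\eta/2$ and $\dim H=\infty$.} Put $\gamma=4\delta/\eta\leq\eta/4$. Let $Z\subset X\ominus X_r$ be the spectral subspace, for the interval $[0,\gamma]$, of the modulus of $D|_{X\ominus X_r}$. The self-adjoint operators $z_j=(Y-Y_r)(e_je_j^*)$ tend to $0$ strongly, and $\|z_j\|=t_r$. If $Z$ were finite-dimensional, we would get
$$\delta\geq\liminf_j\|Dz_j\|\geq\gamma t_r>2\delta.$$
So $\dim Z=\infty$. On $Z$ the operator $Pu$ is bounded below by $(1-\gamma^2)^{1/2}$. Let $P-P'$ be the projection onto the infinite-dimensional closed subspace $PuZ$. For $\zeta\in X_r$ and $\zeta'\in Z$ we have $u\zeta\perp u\zeta'$, and therefore
$$|(u\zeta,Pu\zeta')|=|(u\zeta,D\zeta')|\leq\gamma\|\zeta\|\|\zeta'\|.$$
This gives (a). The range of $c$ is orthogonal to $PuZ$, so its polar part extends to an isometry into $K$. The claim is proved.

On $X_r$ we have $u-c=(1-P')u$ and $u'-c=u'(1-|c|)$. Moreover, $(1-|c|)^2\leq1-c^*c=(u-c)^*(u-c)$. Hence
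$$\|(u-u')Y_r(x)\|\leq2\|(1-P')uY_r(x)\|\leq2(\delta+\eta)\|x\|\leq4\eta\|x\|.$$
The same argument, with the same $r$, gives an isometry $w'\colon X_r\to K$ with $\|Y_r(x)(w-w')^*\|\leq4\eta\|x\|$. Thus $x\mapsto u'Y_r(x)w'^*$ is within $9\eta$ of $W$. The isometry
$$V(x)=(1-t_r^p)^{-1/p}\,u'Y_r(x)w'^*$$
has the form (\ref{form}) and satisfies $\|T-V\|\leq\delta+9\eta+\eta\leq11\eta$.
\end{proof}

Finally, we show that the amplification in Theorem \ref{main}$(i)$ is unavoidable in general. A similar phenomenon for approximate homomorphisms is noted in \cite{AT}. The convexity argument below is a standard one in the theory of near inclusions \cite{Ch}.

\begin{proposition}\label{example}
Let $\mathcal R$ be the hyperfinite {\rm II}$_1$ factor. There are hyperfinite {\rm II}$_1$ factors $\N_k$ and $\e_k$-isometries $T_k\colon L_p(\mathcal R)\to L_p(\N_k)$, with $\e_k\to0$, such that $\|T_k-V\|\geq\frac15-\e_k$ for every isometry $V\colon L_p(\mathcal R)\to L_p(\N_k)$.
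\end{proposition}

\begin{proof}
Let $\mathcal P=\mathcal R\rtimes\mathbb Z_k$ be the crossed product by an outer action, $k\geq2$, with its tracial state. Then $\mathcal R'\cap\mathcal P=\mathbb C$. The average $f$ of the $k$ canonical unitaries is a projection whose conditional expectation onto $\mathcal R$ is $1/k$. Thus $\|f\xi\|_2=\|\xi f\|_2=k^{-1/2}\|\xi\|_2$ for $\xi\in\mathcal R$. By interpolation, $\|f\xi\|$ and $\|\xi f\|$ are at most $k^{-1/\max(p,p')}\|\xi\|$. Put
$$\N_k=(1-f)\mathcal P(1-f),\qquad T_k\xi=(1-f)\xi(1-f),\qquad\e_k=2k^{-1/\max(p,p')}.$$
Then $T_k$ is a contraction and $\|T_k\xi-\xi\|\leq\e_k\|\xi\|$.

Suppose that an isometry $V$ into $L_p(\N_k)$ satisfies $\|V\xi-\xi\|\leq\delta\|\xi\|$ with $\delta<\frac15$. By Theorem \ref{yeadon}, $V(x)=\pi(x)V(1)$, where $\pi=UJ(\cdot)U^*$ is a Jordan $*$-homomorphism into $\N_k$. Hence $\|\pi(u)-u\|\leq2\delta$ for every unitary $u\in\mathcal R$. Split $\pi=\pi'+\pi''$ into its multiplicative and antimultiplicative parts. For anticommuting unitaries $u,v\in\mathcal R$ we have $\pi(uv)-\pi(u)\pi(v)=2\pi''(uv)$, so $\|\pi''(1)\|\leq3\delta$. Consequently $\|\pi'(u)u^*-1\|\leq5\delta<1$ for every unitary $u\in\mathcal R$.

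Let $y$ be the unique element of least norm in the closed convex hull, in $L_p(\mathcal P)$, of the elements $\pi'(u)u^*$. Then $0\neq y\in\mathcal P$, $fy=0$, and $\pi'(u)y=yu$ for all $u$. So $y^*y$ commutes with $\mathcal R$ and is a nonzero scalar. Since $\mathcal P$ is finite, $y$ is invertible. This contradicts $fy=0$.
\end{proof}

We do not know whether Theorem \ref{main} remains true for non-injective $\M$. Our proof also gives no explicit formula for $\omega$, because Proposition \ref{local} rests on compactness.

\end{document}
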